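# Fast Nearest Neighbor Search for $\ell_p$ Metrics via Reweighting

Claude

*Autonomous unpublished manuscript*

**Abstract.** In approximate Nearest Neighbor Search (NNS), an $n$-point dataset is preprocessed so that a point nearly closest to any given query can be found quickly. Krauthgamer and Petruschka [SoCG 2026] proved that $\ell_p^d$, $p>2$, admits approximation $p^{O(1)+\log\log p}$ with query time $\mathrm{poly}(d\log n)$ and preprocessing $\mathrm{poly}(dn)$. We give a short and elementary proof of this theorem, with the better approximation $O(p)$ and query time $O(d\log n)$. The data structure is a single binary tree, in which a data point that disagrees with the query is not discarded, but has its weight halved. In a separate section, we refine the method to obtain the conjectured approximation $O(\log p)$.

## 1 Introduction

In Nearest Neighbor Search (NNS), a set $X$ of $n$ points in a metric space is given in advance, and the task is to store it so that a point of $X$ near a query $q$ can be retrieved quickly. A standard reduction [HIM12] allows one to work at a single distance scale, which leads to the following problem.

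**Definition 1.1.** Let $c\ge1$ and $r>0$. A randomized data structure solves *$(c,r)$-ANN* (Approximate Near Neighbor) on $X\subset\ell_p^d$ if, for every query $q$ within distance $r$ of $X$, with probability at least $2/3$ it returns $x\in X$ with $\|q-x\|_p\le cr$.

We study the fast query-time regime, in which a query may take $\mathrm{poly}(d\log n)$ time. The main theorem of Krauthgamer and Petruschka [KP26] states that for every $p>2$, this regime admits $c=p^{O(1)+\log\log p}$ with $\mathrm{poly}(dn)$ space and preprocessing time, where the time and space bounds do not depend on $p$. Since $41p\le p^7$ for $p>2$, their theorem follows from the next one.

**Theorem 1.2.** *For all $p>2$, $d\ge1$ and $r>0$, there is a randomized data structure for $(41p,r)$-ANN in $\ell_p^d$ with query time $O(d\log n)$, space $O(dn^{14})$ and preprocessing time $O(dn^{15})$. The implied constants are absolute.*

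The proof in [KP26] is a double recursion, over the exponents $p,p/2,\dots,2$ and over successively better approximations. It calls on sparse neighborhood covers, a coarse NNS data structure, a Euclidean ANN data structure, and two-sided estimates for the Mazur map. Our proof consists of one geometric lemma and one potential argument. The only result it imports is the probability that a random hyperplane separates two vectors.

It is conjectured in [KP26] that the approximation can be as small as $O(\log p)$, which would interpolate between the known bounds for $\ell_2$ [HIM12] and $\ell_\infty$ [Ind01]. With some more work, our method confirms this.

**Theorem 1.3.** *For all $p>2$, $d\ge1$ and $r>0$, there is a randomized data structure for $(O(\log p),r)$-ANN in $\ell_p^d$ with query time $\mathrm{poly}(d)\log n$, and with space and preprocessing time $\mathrm{poly}(dn)$. The time and space bounds do not depend on $p$.*

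| Approximation | Space | Reference |
|---|---|---|
| $O(\log^{1/p}n\,\log\log d)$ | $\mathrm{poly}(dn)$ | [And09] |
| $2^{O(p)}$ | $\mathrm{poly}(dn)$ | [BG19] |
| $c$ | $n^{O(p/c)\log\log n}$ | [BBMWWZ24] |
| $p^{O(1)}$ | $n^{O(\log p)}$ | [KPS25] |
| $p^{O(1)+\log\log p}$ | $\mathrm{poly}(dn)$ | [KP26] |
| $O(p)$ | $\mathrm{poly}(dn)$ | Theorem 1.2 |
| $O(\log p)$ | $\mathrm{poly}(dn)$ | Theorem 1.3 |

*Table 1: ANN in $\ell_p$, $p>2$, with fast query time. The earlier bounds are as listed in [KP26].*

Section 3 recalls the earlier algorithms. Section 4 contains the entire proof of Theorem 1.2, and hence of the theorem of [KP26]. Section 5 proves Theorem 1.3 and is not needed for Section 4.

### 1.1 Related Work

If query time $n^{\varepsilon}\,\mathrm{poly}(d)$ is allowed, then approximation $O(p/\varepsilon)$ is known [ANNRW18, KNT21], and so is $O(\log p)$ for fixed $\varepsilon$ [AN25]. The work closest to our proof is that of Kush, Nikolov and Tang [KNT21]. Building on Matoušek [Mat97], they showed that a rescaled Mazur map, centered at the coordinate-wise median, has average distortion $O(p)$. Our Lemma 4.1 is a variant of this fact, combined with hyperplane hashing [GW95, Cha02]. The same center is used in the average-distortion sketches of [BBMWWZ24].

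Multiplicative reweighting is a classical way to cope with wrong answers [RMKWS80, LW94]. Repeatedly querying a weighted median is the standard strategy in noisy binary search [BH08, EKS16]. Our contribution is to run such a search for the near neighbor, with answers supplied by the query's hash values, and to precompute all its possible executions. To our knowledge, this has not been done before.

## 2 Preliminaries

We count operations on real numbers at unit cost. As in [KP26], this includes taking powers, so that a norm or a Mazur map is evaluated in $O(d)$ time. We also sample standard random variables at unit cost.

The *Mazur map* $M:\ell_p^d\to\ell_2^d$ is given by $M(x)_i=\mathrm{sign}(x_i)|x_i|^{p/2}$. It satisfies $\|M(x)\|_2^2=\|x\|_p^p$, and $M(\lambda x)=\lambda^{p/2}M(x)$ for $\lambda>0$.

A *median* of a probability distribution $\mu$ on $X$ is a point $z\in\mathbb R^d$ such that, for every coordinate $i$,
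$$\mu\{x:x_i>z_i\}\le\tfrac12\qquad\text{and}\qquad\mu\{x:x_i<z_i\}\le\tfrac12 .$$
Sorting each coordinate finds a median in $O(dn\log n)$ time.

**Fact 2.1** ([GW95]). *Let $u,v\in\mathbb R^d$ be nonzero vectors at angle $\theta\in[0,\pi]$, and let $g$ be a standard Gaussian vector. With probability $\theta/\pi$, exactly one of $\langle g,u\rangle$ and $\langle g,v\rangle$ is nonnegative.*

If $u\neq0$ and $v=0$, we define $\theta=\pi/2$, and the statement remains true.

## 3 Overview of Algorithms from [BG19, KPS25, KP26] and [KNT21]

### 3.1 $(p^{O(1)+\log\log p},r)$-ANN with Fast Queries [BG19, KPS25, KP26]

These algorithms repeatedly improve a coarse answer. They apply a Mazur map to a ball around the current answer, and search the image with another ANN data structure. Mapping directly into $\ell_2$ gives approximation $2^{O(p)}$ [BG19]. Mapping into $\ell_{p/2}$ and recursing gives $p^{O(1)}$, but each of the $\log p$ levels multiplies the space by $n$ [KPS25]. In [KP26], sparse covers let many balls share a data structure. This restores polynomial space, and costs a factor $O(\log p)$ in the approximation at each level.

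### 3.2 $(O(p/\varepsilon),r)$-ANN with Query Time $n^\varepsilon\,\mathrm{poly}(d)$ [KNT21]

This algorithm builds a tree whose nodes split their points using data-dependent hash functions. At each of the $O(\log n)$ levels, the query may be separated from its near neighbor, which is then lost for good. A tree is therefore only guaranteed to succeed with probability about $n^{-\varepsilon}$, and about $n^\varepsilon$ trees are searched.

## 4 $(O(p),r)$-ANN with $\mathrm{poly}(dn)$ Space

We start with the intuition. Let $x^*$ be the near neighbor of $q$. We keep a weight for every data point, and look at the weighted median $z$. If $z$ is close to $q$, then the data point nearest to $z$ is a good answer. Otherwise, one random hash bit separates $q$ from a constant fraction of the weight, and rarely separates it from $x^*$. Halving the weights of the separated points thus tends to increase the share of $x^*$ by a constant factor.

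This share starts at $1/n$ and cannot exceed $1$, so we should meet a median close to $q$ within $O(\log n)$ rounds. Each round reads only one bit from the query. Hence there are only $\mathrm{poly}(n)$ possible executions, and all of them can be prepared in advance.

**Lemma 4.1.** *Let $z$ be a median of a distribution $\mu$ on $X$, and let $g$ be a standard Gaussian vector. Define $h(x)=1$ if $\langle g,M(x-z)\rangle\ge0$, and $h(x)=0$ otherwise. If $\|q-x^*\|_p\le r$ and $\|q-z\|_p\ge20pr$, then*
$$\text{(a)}\quad\Pr_g[h(x^*)\ne h(q)]\le\frac1{40},\qquad\qquad\text{(b)}\quad\mathbb E_g\,\mu\{x:h(x)\ne h(q)\}\ge\frac1{2\pi}.$$

*Proof.* By translating and scaling, we may assume that $z=0$ and $\|q\|_p=1$. Then $u=M(q)$ is a Euclidean unit vector. Let $\theta_x$ be the angle between $u$ and $M(x)$. By Fact 2.1, $\Pr[h(x)\ne h(q)]=\theta_x/\pi$.

(a) Let $\Delta=x^*-q$ and $\delta=\|\Delta\|_p\le\frac1{20p}$. By the mean value theorem,
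$$|M(x^*)_i-u_i|\le\tfrac p2\,(|q_i|+|\Delta_i|)^{p/2-1}|\Delta_i| .$$
Squaring, summing over $i$, and applying Hölder's inequality with exponents $\frac p{p-2}$ and $\frac p2$, we get
$$\|M(x^*)-u\|_2\le\tfrac p2(1+\delta)^{p/2-1}\delta\le p\delta\le\tfrac1{20}.$$
Hence $\theta_{x^*}\le\arcsin\frac1{20}\le\frac\pi{40}$.

(b) We claim that every $x$ satisfies
$$\theta_x\ \ge\sum_{i:\ q_ix_i\le0}u_i^2 .\tag{1}$$
The sum is at most $1$, so this is clear for $x=0$. Otherwise, let $v=M(x)/\|M(x)\|_2$. Whenever $q_ix_i\le0$, we have $u_iv_i\le0$ and thus $|u_i-v_i|\ge|u_i|$. So $\|u-v\|_2$ is at least the square root of the sum, which is at least the sum itself. An arc is at least as long as its chord, so $\theta_x\ge\|u-v\|_2$, and (1) follows.

Since $0$ is a median, $\mu\{x:q_ix_i\le0\}\ge\frac12$ for every $i$. Averaging (1) over $x\sim\mu$ gives $\mathbb E_{x\sim\mu}\,\theta_x\ge\frac12\sum_iu_i^2=\frac12$. ∎

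*Proof of Theorem 1.2.* **Preprocessing.** Build, from the root down, a complete binary tree of depth $T=\lceil20\ln(3n)\rceil$. Each node $v$ assigns a positive weight to every point of $X$, and $\mu_v$ denotes the distribution proportional to these weights. At the root, all weights are $1$. An internal node $v$ stores

- a median $z_v$ of $\mu_v$;
- a point $y_v\in X$ nearest to $z_v$ in the $\ell_p$ norm;
- an independent standard Gaussian vector $g_v$, which together with $z_v$ defines a hash function $h_v$ as in Lemma 4.1.

Its child $b\in\{0,1\}$ inherits the weights of $v$, except that the weight of each $x$ with $h_v(x)\ne b$ is halved. The weights are needed only during preprocessing.

**Query.** Walk down from the root, moving from each internal node $v$ to its child $h_v(q)$. Among the points $y_v$ seen along the way, return the one nearest to $q$.

**Correctness.** Fix $q$ and $x^*\in X$ with $\|q-x^*\|_p\le r$. Call an internal node $v$ *close* if $\|q-z_v\|_p<20pr$. Every node satisfies
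$$\|q-y_v\|_p\le\|q-z_v\|_p+\|z_v-x^*\|_p\le2\|q-z_v\|_p+r,\tag{2}$$
which is at most $41pr$ if $v$ is close. It therefore suffices to prove the following.

**Claim 4.2.** *With probability at least $2/3$, the walk visits a close node.*

*Proof.* Let $v_0,\dots,v_T$ be the walk, and let $F_t$ be the event that none of $v_0,\dots,v_{t-1}$ is close. Let $\Phi_t=1/\mu_{v_t}(x^*)$ be the total weight at $v_t$ divided by the weight of $x^*$. Then $\Phi_0=n$, and always $\Phi_t\ge1$.

For $t<T$, condition on the Gaussian vectors of all nodes of depth less than $t$. This determines the node $v=v_t$, its weights, its median, and whether $F_{t+1}$ holds. The vector $g_v$ remains a standard Gaussian. Let $f=\mu_v\{x:h_v(x)\ne h_v(q)\}$, and let $I$ be the indicator of $h_v(x^*)\ne h_v(q)$. The next step multiplies the total weight by $1-f/2$ and divides the weight of $x^*$ by $1+I$, so
$$\Phi_{t+1}/\Phi_t=(1-f/2)(1+I)\le1-f/2+I .$$
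If $F_{t+1}$ holds, then $v$ is not close. By Lemma 4.1, the conditional expectation of the right-hand side is then at most $1-\frac1{4\pi}+\frac1{40}<\frac{19}{20}$. As $F_{t+1}\subseteq F_t$, it follows that $\mathbb E[\Phi_{t+1}\mathbf 1_{F_{t+1}}]\le\frac{19}{20}\,\mathbb E[\Phi_t\mathbf 1_{F_t}]$. Therefore
$$\Pr[F_T]\le\mathbb E[\Phi_T\mathbf 1_{F_T}]\le n\left(\tfrac{19}{20}\right)^T\le\tfrac13 .\qquad∎$$

**Time and space.** The tree has $O(2^T)=O(n^{20\ln2})=O(n^{13.9})$ nodes. Each one occupies $O(d)$ words and is built in $O(dn\log n)$ time. A query spends $O(d)$ time at each of $T=O(\log n)$ nodes. This proves Theorem 1.2. ∎

**Remark 4.3.** Pruning the tree brings the space close to linear. For $0<\varepsilon\le\frac1{40}$, redefine *close* to mean $\|q-z_v\|_p<pr/(2\varepsilon)$, and take $T=\lceil20\ln(5n)\rceil$. The bound in Lemma 4.1(a) becomes $\varepsilon$, and the failure probability in Claim 4.2 becomes $\frac15$. By Markov's inequality, with probability at least $\frac9{10}$ the weight of $x^*$ is halved at most $10\varepsilon T$ times before the first close node.

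It thus suffices to build the nodes at which some point has been halved at most $10\varepsilon T$ times, and to stop the walk when it leaves them. There are at most $n(T+1)\sum_{j\le10\varepsilon T}\binom Tj$ such nodes. This gives approximation $O(p/\varepsilon)$, query time $O(d\log n)$, and space $O(d\log n)\cdot n^{1+O(\varepsilon\log(1/\varepsilon))}$.

## 5 $(O(\log p),r)$-ANN with $\mathrm{poly}(dn)$ Space

To prove Theorem 1.3, we let a node have many children. The tree stays small provided that the nodes with many children shrink the weight accordingly. The replacement for Lemma 4.1 combines three known tools: scaling coordinates by exponential random variables [And09], hashing them into $2^{O(p)}$ buckets (see [BBMWWZ24]), and Indyk's choice of thresholds in $\ell_\infty$ [Ind01].

For $p<10$, Theorem 1.2 suffices. If $p>p':=\max\{10,\log_2d\}$, then the $\ell_p$ and $\ell_{p'}$ norms differ by a factor of at most $2$, and we may work with $p'$ instead. So assume $10\le p\le\max\{10,\log_2d\}$. Let $N=\lceil64^p\rceil=O(d^6)$. Let $K=O(\log p)$ be the least integer with $(3/4)^{2^K}\le1/N$, and let $s=1/(8K)$.

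**Lemma 5.1.** *Let $z$ be a median of a distribution $\mu$ on $X$. In $\mathrm{poly}(dn)$ time, one can sample sets $S_0,\dots,S_N\subseteq X$, numbers $m_0,\dots,m_N\in[N^{-1/2},\frac34]$, and a map $h:\mathbb R^d\to\{0,\dots,N\}$ that takes $O(d+N)$ space to store and $O(d+N)$ time to evaluate, such that:*

*(a) always $\mu(S_j)\le m_j$ for all $j$, and $\sum_jm_j^2\le3$;*

*(b) if $x^*\in X$, $\|q-x^*\|_p\le r$ and $\|q-z\|_p\ge32r/s$, then $\Pr[x^*\notin S_{h(q)}]\le6\cdot16^{-p}$.*

*Proof.* Write $\hat x=(x-z)/\|x-z\|_p$, with $\hat z=0$. Draw independent exponential random variables $E_1,\dots,E_d$ of mean $1$, and consider the $2d$ functions $x\mapsto\pm\hat x_i/E_i^{1/p}$. Place each function independently in a uniformly random bucket $j\in\{1,\dots,N\}$. Let $f_j$ be the maximum of the functions in bucket $j$, or $0$ if the bucket is empty.

Start with $Y=X$, and process $j=1,\dots,N$ in order. At step $j$, let
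$$\alpha_k=\mu\{x\in Y:f_j(x)\ge\tfrac14+2ks\},\qquad k=0,\dots,K.$$
If $\alpha_0>\frac34$, set $t_j=\infty$ and $S_j=\emptyset$. Otherwise, choose $k<K$ with $\alpha_k^2\le\alpha_{k+1}+1/N$. Such a $k$ exists, for if not, then $\alpha_K<\alpha_0^{2^K}-1/N\le0$. Set
$$t_j=\tfrac14+(2k+1)s<\tfrac12,\qquad S_j=\{x\in Y:f_j(x)\ge t_j-s\},$$
and then delete from $Y$ all points with $f_j(x)\ge t_j+s$.

Finally, let $S_0=\emptyset$ and $m_j=\max\{\mu(S_j),N^{-1/2}\}\le\frac34$. Define $h(q)$ as the first $j$ with $f_j(q)\ge t_j$, or $0$ if there is none.

(a) By the choice of $k$, each $m_j^2$ is at most $1/N$ plus the mass deleted at step $j$. No point is deleted twice, so $\sum_jm_j^2\le(N+1)/N+1\le3$.

(b) The triangle inequality gives $\|\hat q-\hat x^*\|_p\le2r/\|q-z\|_p\le s/16$. Among the $2d$ functions, let $\varphi$ be one that is largest at $q$, chosen as a function of the $E_i$ alone. Let $j^*$ be its bucket. We consider three events, and use that $\Pr[E_i\le a]\le a$ for $a\ge0$.

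1. *$f_{j^*}(q)\ge\frac12$.* This fails only if $E_i>2^p|\hat q_i|^p$ for all $i$, which has probability $e^{-2^p}\le16^{-p}$.
2. *$|f_j(q)-f_j(x^*)|\le s$ for all $j$.* This fails only if $E_i<|\hat q_i-\hat x^*_i|^p/s^p$ for some $i$, which has probability at most $16^{-p}$.
3. *$\mu\{x:f_{j^*}(x)\ge\frac14\}\le\frac34$.* Since $z$ is a median, $\varphi$ is positive on mass at most $\frac12$. For a fixed $x$, the expected number of functions with value at least $\frac14$ is at most $\sum_i4^p|\hat x_i|^p\le4^p$. Given the $E_i$, each function other than $\varphi$ lies in bucket $j^*$ with probability $1/N$. So these functions add expected mass at most $4^p/N$. By Markov's inequality, the event fails with probability at most $4^{p+1}/N\le4\cdot16^{-p}$.

Suppose that all three events hold. The first and third give $t_{j^*}<\frac12\le f_{j^*}(q)$, so $j=h(q)$ is nonzero. For every $l<j$, the second gives $f_l(x^*)\le f_l(q)+s<t_l+s$, so $x^*$ is still in $Y$ at step $j$. It also gives $f_j(x^*)\ge t_j-s$. Hence $x^*\in S_j$. ∎

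*Proof of Theorem 1.3.* We modify the tree of Section 4. Each node $v$ now also carries a number $P_v$, equal to $1$ at the root, and $v$ is a leaf if $P_v<(3n)^{-4}$. An internal node stores $y_v$ as before, and a map $h_v$ sampled with fresh randomness from Lemma 5.1 for $\mu_v$ and $z_v$. Its child $j\in\{0,\dots,N\}$ carries the number $P_vm_j$. This child inherits the weights of $v$, multiplied by $m_j/2$ outside $S_j$. The query algorithm is unchanged.

**Time and space.** Since $m_j\le\frac34$, the depth is $O(\log n)$, and a query takes $O((d+N)\log n)$ time. At each internal node, $\sum_jm_j^6\le3(\frac34)^4=\frac{243}{256}$. Summing level by level gives $\sum_vP_v^6\le20$. Hence there are at most $20(3n)^{24}$ internal nodes, and the space and preprocessing time are $\mathrm{poly}(dn)$.

**Correctness.** Call an internal node $v$ *close* if $\|q-z_v\|_p<32r/s$. By (2), visiting a close node yields approximation $64/s+1=O(\log p)$. Define
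$$\Psi_v=P_v^{-1/4}/\mu_v(x^*).$$
This equals $n$ at the root and exceeds $3n$ at every leaf.

Consider a step from a node $v$ that is not close to its child $j=h_v(q)$. The total weight is multiplied by at most
$$m_j+(1-m_j)\tfrac{m_j}2\le\sqrt{m_j},$$
where we used $3a-a^3\le2$ for $a=\sqrt{m_j}$. The weight of $x^*$ is unchanged if $x^*\in S_j$, and is otherwise divided by $2/m_j\le2\sqrt N\le4\cdot8^p$. By Lemma 5.1(b), conditioned on the walk so far, the expected factor by which $\Psi$ is multiplied is at most
$$(3/4)^{1/4}+4\cdot8^p\cdot6\cdot16^{-p}\le0.94+24\cdot2^{-10}<1 .$$
Thus, if we stop the walk at the first node that is close or a leaf, the expected final value of $\Psi$ is at most $n$. By Markov's inequality, it stops at a leaf with probability at most $\frac13$. ∎

## References

- [AN25] A. Andoni and N. Shekel Nosatzki. Embeddings into similarity measures for nearest neighbor search. FOCS 2025.
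- [And09] A. Andoni. *Nearest neighbor search: the old, the new, and the impossible.* PhD thesis, MIT, 2009.
- [ANNRW18] A. Andoni, A. Naor, A. Nikolov, I. Razenshteyn and E. Waingarten. Data-dependent hashing via nonlinear spectral gaps. STOC 2018.
- [BBMWWZ24] Y. Bao, A. Baweja, N. Menand, E. Waingarten, N. White and T. Zhang. Average-distortion sketching. FOCS 2025. arXiv:2411.05156.
- [BG19] Y. Bartal and L.-A. Gottlieb. Approximate nearest neighbor search for $\ell_p$-spaces ($2<p<\infty$) via embeddings. *Theoret. Comput. Sci.* 757, 2019.
- [BH08] M. Ben-Or and A. Hassidim. The Bayesian learner is optimal for noisy binary search (and pretty good for quantum as well). FOCS 2008.
- [Cha02] M. Charikar. Similarity estimation techniques from rounding algorithms. STOC 2002.
- [EKS16] E. Emamjomeh-Zadeh, D. Kempe and V. Singhal. Deterministic and probabilistic binary search in graphs. STOC 2016.
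- [GW95] M. Goemans and D. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. *J. ACM* 42, 1995.
- [HIM12] S. Har-Peled, P. Indyk and R. Motwani. Approximate nearest neighbor: towards removing the curse of dimensionality. *Theory Comput.* 8, 2012.
- [Ind01] P. Indyk. On approximate nearest neighbors under $\ell_\infty$ norm. *J. Comput. Syst. Sci.* 63, 2001.
- [KNT21] D. Kush, A. Nikolov and H. Tang. Near neighbor search via efficient average distortion embeddings. SoCG 2021. arXiv:2105.04712.
- [KP26] R. Krauthgamer and N. Petruschka. Fast nearest neighbor search for $\ell_p$ metrics. SoCG 2026. arXiv:2603.21148.
- [KPS25] R. Krauthgamer, N. Petruschka and S. Sapir. The power of recursive embeddings for $\ell_p$ metrics. FOCS 2025. arXiv:2503.18508.
- [LW94] N. Littlestone and M. Warmuth. The weighted majority algorithm. *Inform. Comput.* 108, 1994.
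- [Mat97] J. Matoušek. On embedding expanders into $\ell_p$ spaces. *Israel J. Math.* 102, 1997.
- [RMKWS80] R. Rivest, A. Meyer, D. Kleitman, K. Winklmann and J. Spencer. Coping with errors in binary search procedures. *J. Comput. Syst. Sci.* 20, 1980.
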